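\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\PU}{\mathrm{PU}}

\title[Modular forms and hyperbolic mirror arrangements]{Modular forms and geometric structures on the complement of a hyperbolic mirror arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

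\begin{document}

\begin{abstract}
We construct a lift from modular forms to complex hyperbolic structures. For a Picard modular group in $\PU(n,1)$, $n\geq3$, every reflective weakly holomorphic form of weight $-(n+1)$ determines a linear family of projective structures on the mirror complement. Near the origin these are complex hyperbolic, and their cone angles are read off from the principal part of the form. The lift rests on a cohomological criterion, valid for all lattices, which describes exactly the possible cone angles. Eisenstein series give nontrivial families in every dimension from $3$ to $8$. For the Eisenstein--Picard modular groups we determine all the structures: the cone angles can be varied if and only if $n\leq8$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the variation of cone angles along the mirrors of a ball quotient. The main source of nonarithmetic lattices in $\PU(n,1)$ is the following procedure: one takes a discrete reflection group, varies the angles around its mirrors, and stops at values for which the result is an orbifold again. The constructions of Deligne--Mostow \cite{DM} and Barthel--Hirzebruch--H\"ofer \cite{BHH} were put in this form by Couwenberg, Heckman and Looijenga \cite{CHL}, who treat the finite reflection groups. Shen \cite{Shen} developed the theory for affine Weyl groups, that is, for toric mirror arrangements, and Deraux \cite{Deraux} used a complex crystallographic group. Nonarithmetic lattices are still known only for $n\leq3$; see \cite{Yu} for a recent account. After the spherical and the flat groups there remain the lattices in $\PU(n,1)$ themselves. Here the finite sum over the mirrors which defines the connections of \cite{CHL,Shen} is no longer available. We show that modular forms take its place.

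We begin in Section \ref{sec:proj} with projective structures. Let $\Gamma$ be any lattice acting on the ball $\B$ of dimension $n\geq3$, and let $\B^\circ$ be the complement of its mirrors. Given $\Gamma$-invariant real multiplicities $\kappa=(\kappa_H)$, we ask for an invariant projective structure on $\B^\circ$ with exponent $1-\kappa_H$ along each mirror $H$. Writing $\pi_H$ for the traceless part of the projection onto the normal line of $H$, we form the class
\[
c(\kappa)=\sum_H\kappa_H\,[H]\otimes\pi_H\in H^2(\Gamma,\mathfrak{sl}_{n+1}(\C)).
\]
We prove that the structure exists if and only if $c(\kappa)=0$, and that it is then unique (Theorem \ref{thm:proj}). No smallness of $\kappa$ is assumed. Thus the nonlinear flatness equations reduce to a linear condition.

In Section \ref{sec:hyp} we show that for $\kappa$ in an open neighbourhood of $0$ in $\ker c$ the developing map takes its values in a ball (Theorem \ref{thm:hyp}). This gives a complex hyperbolic metric with cone angle $2\pi(1-\kappa_H)$ along $H$. The quotient $\Gamma\backslash\B$ may have cusps.

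Section \ref{sec:mod} contains the main results. Let $\Gamma$ come from a Hermitian lattice $L$ over an imaginary quadratic ring. Let $f$ be a weakly holomorphic modular form of weight $-(n+1)$ for the dual Weil representation of $L$, with Fourier coefficients $a(m,\mu)$. Put
\[
\kappa_f(H)=\sum_{0\neq v\in L^\vee,\ v\perp H}\langle v,v\rangle\,a(-\langle v,v\rangle,v).
\]
If $\kappa_f$ is real, invariant and supported on the mirrors, then all its real multiples are realized by projective structures, and the small ones by complex hyperbolic metrics (Theorem \ref{thm:lift}). The forms $E_{11-n}/\Delta$ give Eisenstein and Gaussian examples as long as the Eisenstein series converges, that is, for $n\leq8$ (Theorem \ref{thm:eis}). For $\PU(n,1;\Z[\omega])$ we find all the structures (Theorem \ref{thm:sharp}). If $n\leq8$ they form one line, on which the two cone angles of the quotient are
\[
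2\pi\bigl(\tfrac12-t\bigr)\qquad\text{and}\qquad 2\pi\bigl(\tfrac16+(n-4)t\bigr).
\]
If $n\geq9$ there is only the standard structure, and the obstruction is the Coxeter--Todd lattice.

The model for the lift is the work of Borcherds \cite{Bo1,Bo2}, in which forms of weight $1-n$ give automorphic forms with prescribed divisor. The modularity theorem that we use is due to Funke and Millson \cite{FM}. Geodesic hypersurfaces with local coefficients entered deformation theory in the work of Johnson and Millson \cite{JM}, and the use of Hodge theory to control obstructions goes back to Goldman and Millson \cite{GoM}. For compact quotients and $\kappa=0$ the uniqueness statement is known \cite{Kl}. Cone deformations of real hyperbolic $3$-manifolds were constructed by Hodgson and Kerckhoff \cite{HK}, and a numerical criterion for weighted line arrangements was found by Panov \cite{Pa}. We do not decide when the deformed holonomy is discrete, and we obtain no new nonarithmetic lattice.

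\section{Projective structures}\label{sec:proj}

The aim of this section is to find all multiplicities that are realized by a projective structure. In Section \ref{ss:conn} we describe projective structures by connections. In Section \ref{ss:class} we introduce the class $c(\kappa)$ and show that it has to vanish. In Section \ref{ss:flat} we construct a flat connection when it does.

\subsection{Projective structures and connections}\label{ss:conn}

Let $V$ be a complex vector space with a Hermitian form $\langle\,,\rangle$ of signature $(n,1)$. Throughout, $n\geq3$. Let $\B\subset\PP(V)$ be the ball of negative lines, $T$ its tangent sheaf and $\cL\subset\cO_\B\otimes V$ the tautological line bundle. Put $\g=\mathfrak{sl}(V)$, with real form $\mathfrak{su}(V)$. The filtration
\[
F^1=\{A: AV\subset\cL,\ A\cL=0\},\qquad F^0=\{A:A\cL\subset\cL\},\qquad F^{-1}=\cO_\B\otimes\g
\]
makes $\g$ a polarized real variation of Hodge structure of weight $0$. We have $\Gr^1=\Omega^1$, $\Gr^0=\mathrm{End}(T)$ and $\Gr^{-1}=T$. Exterior differentiation induces $\cO$-linear maps $\theta:\Omega^k\otimes\Gr^p\to\Omega^{k+1}\otimes\Gr^{p-1}$. For $\xi\in\Gr^1$, $A\in\Gr^0$ and $a,b\in T$ they are given by
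\[
(\theta\xi)(a)\,b=\xi(a)b+\xi(b)a,\qquad (\theta A)(a)=-Aa .
\]

\begin{lemma}\label{lem:inj}
For $k<n$ the map $\theta:\Omega^k\otimes\Gr^1\to\Omega^{k+1}\otimes\Gr^0$ is injective on every fibre.
\end{lemma}

\begin{proof}
Suppose $\theta C=0$. Take independent vectors $a_0,\dots,a_k$ and put $\xi_j=(-1)^jC(a_0,\dots,\widehat{a_j},\dots,a_k)$. Then $\sum_j(\xi_j(a_j)b+\xi_j(b)a_j)=0$ for all $b$. Taking the trace in $b$ gives $\sum_j\xi_j(a_j)=0$. Hence $\sum_j\xi_j(b)a_j=0$, and all $\xi_j$ vanish.
\end{proof}

The middle cohomology of the complex
\begin{equation}\label{eq:gr}
\Gr^1\longrightarrow\Omega^1\otimes\Gr^0\longrightarrow\Omega^2\otimes\Gr^{-1}
\end{equation}
is the vector bundle $\cS=(\mathrm{Sym}^2\Omega^1\otimes T)/\theta(\Omega^1)$. The \emph{Schwarzian} of a local biholomorphism $\varphi$ from $\B$ to $\PP^n$ is the class $S(\varphi)\in\cS$ of $(d\varphi)^{-1}\partial^2\varphi$, computed in affine coordinates. It is independent of these coordinates, it satisfies $S(\psi\varphi)=S(\varphi)+\varphi^*S(\psi)$, and it determines $\varphi$ up to a projective transformation \cite{Yo}. So a projective structure on an open subset of $\B$ is determined by a section $S$ of $\cS$.

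\begin{lemma}\label{lem:conn}
Let $A$ be a local section of $\Omega^1\otimes F^0$ such that $d-A$ is flat, and let $A_0$ be its image in $\Omega^1\otimes\Gr^0$.
\begin{enumerate}
\item The position of $\cL$ in a flat frame is a local biholomorphism to $\PP(V)$, and its Schwarzian is the class of $-A_0$.
\item If $d-A'$ is also flat and $A'-A\equiv df$ modulo $\Omega^1\otimes F^1$, with $f\in F^1$, then the gauge transformation $1+f$ carries $d-A$ to $d-A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be the section of $\cL$ given by an affine chart, and write $Az=\lambda z$ with $\lambda$ a $1$-form. If $dg=Ag$, the map in question is $[Z]$, where $Z=g^{-1}z$. Modulo $Z$ we find $\partial_aZ\equiv g^{-1}a$ and
\[
\partial_b\partial_aZ\equiv-\partial_{A_0(b)a}Z-\lambda(a)\partial_bZ-\lambda(b)\partial_aZ .
\]
This proves (1). In (2), the transformed connection is flat and differs from $d-A'$ by a section $Q$ of $\Omega^1\otimes F^1$. Comparing curvatures modulo $F^1$ gives $\theta Q=0$, so $Q=0$.
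\end{proof}

\subsection{The class of a multiplicity parameter}\label{ss:class}

Let $\Gamma\subset\PU(V)$ be a lattice. A \emph{mirror} is a hyperplane $H=\B\cap\PP(v^\perp)$ whose pointwise stabilizer in $\Gamma$ has order $m_H\geq2$. We put
\[
\pi_H=\pi_v=\frac{\langle\,\cdot\,,v\rangle}{\langle v,v\rangle}\,v-\frac{1}{n+1}\,\mathrm{id}\in\g .
\]
Let $\B^\circ$ be the complement of the mirrors, and let $K$ be the finite dimensional space of real $\Gamma$-invariant functions $\kappa=(\kappa_H)$ on the set of mirrors. Near a point of $H$ we use affine coordinates $(w,y)\in\C\times\C^{n-1}$ in which the reflections in $H$ take the form $(w,y)\mapsto(\zeta w,y)$.

\begin{definition}
A \emph{Dunkl structure} with multiplicity $\kappa\in K$ is a $\Gamma$-invariant projective structure on $\B^\circ$ whose Schwarzian $S$ has the following property: for each mirror $H$, the section
\[
S+\kappa_H\,\frac{dw^2}{w}\otimes\partial_w
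\]
of $\cS$ is holomorphic at the points of $H$ that lie on no other mirror.
\end{definition}

This is the singularity of the map $(w,y)\mapsto(w^{1-\kappa_H},y)$.

Choose a torsion free normal subgroup $\Gamma_1\subset\Gamma$ of finite index which lifts to $\mathrm{SU}(V)$ and has unipotent cusp stabilizers. Then $X=\Gamma_1\backslash\B$ is smooth, and it is the complement of a finite set in a projective variety $X^*$ \cite{Mok}. The group $G=\Gamma/\Gamma_1$ acts on $X$. The mirrors map to smooth divisors, namely components of fixed loci of elements of $G$. Let $D$ be their union and $D^\circ$ its smooth locus, and put
\[
U=X-D,\qquad X'=U\cup D^\circ .
\]
We regard $\g$ as a local system on $X$, and we use the following known facts.

\begin{enumerate}
\item[(a)] $H^1(X,\g)=0$ \cite{We,GR}.
\item[(b)] Let $Y$ be a general two dimensional linear section of $X^*$. It is a smooth projective surface in $X$, and $H^k(X,\g)\to H^k(Y,\g)$ is bijective for $k=1$ and injective for $k=2$ \cite[II.1.2]{GM}.
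\item[(c)] For a smooth variety $Z$ mapping to $X$, the groups $H^k(Z,\g)$ carry functorial real mixed Hodge structures, compatible with Gysin sequences, and pure of weight $k$ if $Z$ is projective. The Hodge filtration is induced by the filtered logarithmic de Rham complex of the canonical extension of $\g$ to a normal crossing compactification. The associated spectral sequence degenerates at $E_1$ \cite{Sa}.
\end{enumerate}

By (b) and (c), $H^2(X,\g)$ is pure of weight $2$. Since $X-X'$ has complex codimension at least two, $X$ and $X'$ have the same cohomology in degrees at most $2$. The Gysin sequence therefore reads
\begin{multline}\label{eq:gysin}
0\to H^1(U,\g)\xrightarrow{\mathrm{Res}}H^0(D^\circ,\g)(-1)\to H^2(X,\g)\\
\to H^2(U,\g)\xrightarrow{\mathrm{Res}}H^1(D^\circ,\g)(-1).
\end{multline}
The elements $\kappa_H\pi_H$ form a section $\kappa\pi\in H^0(D^\circ,\g)$. It has Hodge type $(0,0)$, because $\pi_H$ lies in $F^0$ along $H$ and $i\pi_H$ is real. We define
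\[
c(\kappa)\in H^2(X,\g)^G=H^2(\Gamma,\g)
\]
to be its image in \eqref{eq:gysin}. This class has type $(1,1)$. We put $K_0=\ker c\subset K$.

\begin{proposition}\label{prop:nec}
If a Dunkl structure with multiplicity $\kappa$ exists, then it is unique and $c(\kappa)=0$.
\end{proposition}

\begin{proof}
By Hartogs' theorem, near any point of $X$ the section $-S$ is represented by a symmetric tensor
\[
A_0=\sum_H\kappa_H\frac{dw_H}{w_H}\otimes(dw_H\otimes\partial_{w_H})+\text{holomorphic},
\]
where $H$ runs over the mirrors through the point. Two such representatives differ by $\theta\xi$ with $\xi$ holomorphic.

Take $Y$ as in (b), transversal to the strata of $D$, and let $\overline Y\to Y$ be an embedded resolution of $D\cap Y$. We pull back $A_0$ to $\overline Y$ as a logarithmic $1$-form with values in $\Gr^0$. We obtain a global section of the middle cohomology sheaf of the logarithmic version of \eqref{eq:gr} on $\overline Y$. The first map of that complex is injective. So this section is a class in its first hypercohomology, which is $\Gr^1_FH^1(U\cap Y,\g)$ by (c).

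The residue of this class along $D^\circ\cap Y$ is the image of $\kappa\pi$ in $\Gr^0$. By the Gysin sequence for $Y$, the image of $c(\kappa)|_Y$ in $\Gr_F^1H^2(Y,\g)$ is zero. As $c(\kappa)|_Y$ has type $(1,1)$, it vanishes, and (b) gives $c(\kappa)=0$.

The difference of two Schwarzians with the same $\kappa$ is a holomorphic section of $\cS$ on $X$. The same construction gives a class in $\Gr^1_FH^1(Y,\g)$, and this group is zero by (a) and (b). So a local representative $A_0$ of the difference satisfies $A_0(a,a)\in\C a$ for all $a$ tangent to $Y$. As $Y$ varies, these vectors fill an open subset of $TX$. Hence $A_0(a,a)\in\C a$ for all $a$, which means that $A_0\in\theta(\Omega^1)$.
\end{proof}

\subsection{Flatness}\label{ss:flat}

Now let $\kappa\in K_0$. By \eqref{eq:gysin} there is a unique class $\alpha\in H^1(U,\g)$ with residue $\kappa\pi$. It is $G$-invariant and linear in $\kappa$. Since morphisms of mixed Hodge structures are strict, $\alpha\in F^1\cap\overline{F^1}$. The cup product and the Lie bracket give a class $[\alpha,\alpha]\in H^2(U,\g)$.

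\begin{lemma}\label{lem:square}
We have $[\alpha,\alpha]=0$.
\end{lemma}

\begin{proof}
We first show that its residue vanishes. Take a component of $D^\circ$, coming from a mirror $H$ with normal vector $v$. Let $s\in G$ be the image of a reflection in $H$. Choose an $s$-invariant tubular neighbourhood $N$ of the component, and put $N^\circ=N\cap U$. On $N$ the local system splits as
\[
\g=\C\pi_H\oplus\mathfrak{sl}(v^\perp)\oplus\g'',
\]
where $\g''$ consists of the off-diagonal blocks. The element $s$ acts on $N^\circ$ by rotating the fibres. This rotation is isotopic to the identity, so $s$ acts on $H^1(N^\circ,\g)$ through its action on the coefficients. It fixes no nonzero vector of $\g''$. Hence $\alpha|_{N^\circ}=\alpha_0+\alpha'$, with coefficients in $\C\pi_H$ and $\mathfrak{sl}(v^\perp)$ respectively.

The residue of $\alpha'$ is zero, so $\alpha'$ extends to $N$. Since $\pi_H$ commutes with $\mathfrak{sl}(v^\perp)$, we have $[\alpha,\alpha]=[\alpha',\alpha']$ on $N^\circ$. This class also extends to $N$, and so has no residue.

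By \eqref{eq:gysin}, $[\alpha,\alpha]$ lies in the image of $H^2(X,\g)$, which is pure of weight $2$. On the other hand, the product of forms respects the Hodge filtration, so $[\alpha,\alpha]\in F^2\cap\overline{F^2}$. In weight $2$ this intersection is zero.
\end{proof}

\begin{theorem}\label{thm:proj}
A Dunkl structure with multiplicity $\kappa$ exists if and only if $c(\kappa)=0$. It is unique, and its Schwarzian depends linearly on $\kappa\in K_0$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:nec} it remains to construct the structure for $\kappa\in K_0$. Choose a $G$-equivariant normal crossing compactification of $U$ that contains $X'$. By (c), $\alpha$ comes from a unique class in the first hypercohomology of
\[
F^1\longrightarrow\Omega^1(\log)\otimes F^0\longrightarrow\Omega^2(\log)\otimes F^{-1}\longrightarrow\cdots .
\]
So there are an open cover $(O_i)$ of $X'$ and closed forms $\Omega_i\in\Omega^1(\log D)\otimes F^0$ on $O_i$, with residue $\kappa\pi$, such that
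\[
\Omega_i-\Omega_j=df_{ij},\qquad f_{ij}\in F^1 .
\]
The class of $\Omega_i$ modulo $dF^1$ is $G$-invariant. We refine the cover and average, so that $\Omega_i$ is invariant under the reflections in $H$ whenever $O_i$ meets the image of $H$.

Near such a mirror write $\Omega_i=\kappa_H\pi_H\,dw/w+\Omega_i'$. The form $\Omega_i'$ is holomorphic and invariant, so its pullback to $H$ commutes with $\pi_H$. It follows that
\[
\Omega_i\wedge\Omega_i=\kappa_H\frac{dw}{w}\wedge[\pi_H,\Omega'_i]+\Omega_i'\wedge\Omega_i'
\]
is holomorphic on $O_i$.

The square of our hypercohomology class lies in the second hypercohomology of the next step of the filtration,
\[
0\longrightarrow\Omega^1(\log)\otimes F^1\longrightarrow\Omega^2(\log)\otimes F^0\longrightarrow\cdots .
\]
By (c) this group injects into $H^2(U,\g)$, so the square is zero by Lemma \ref{lem:square}. Restricting to stalks, we find that locally on $O_i\cap U$
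\[
\Omega_i\wedge\Omega_i=dP_i,\qquad P_i\in\Omega^1\otimes F^1 .
\]
Reduction modulo $F^1$ gives $\theta P_i=(\Omega_i\wedge\Omega_i)_0$. By Lemma \ref{lem:inj} this determines $P_i$, and shows that it is holomorphic on all of $O_i$.

Put $A_i=\Omega_i+P_i$. The form
\[
C=dA_i-A_i\wedge A_i=-\Omega_i\wedge P_i-P_i\wedge\Omega_i
\]
lies in $\Omega^2\otimes F^1$. The Bianchi identity $dC=A_i\wedge C-C\wedge A_i$ shows that $\theta C=0$. Since $n\geq3$, Lemma \ref{lem:inj} gives $C=0$. Thus $d-A_i$ is flat.

By Lemma \ref{lem:conn}(1) we obtain a projective structure on $O_i\cap U$ whose Schwarzian is the class of $-(\Omega_i)_0$. These classes agree on overlaps, are $G$-invariant, have the required poles, and are linear in $\kappa$.
\end{proof}

The $f_{ij}$ form a cocycle, and the product of two elements of $F^1$ is zero. By Lemma \ref{lem:conn}(2), the maps $1+f_{ij}$ therefore glue the connections $d-A_i$ to a flat logarithmic connection $\nabla^\kappa$ on $X'$. If we make our choices for a basis of $K_0$, all these data are polynomial in $\kappa$. We obtain monodromy representations
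\[
\rho_\kappa:\pi_1(U)\to\mathrm{SL}(V)
\]
that depend analytically on $\kappa\in K_0$.

\section{Hyperbolic structures}\label{sec:hyp}

We now show that the Dunkl structures near $\kappa=0$ are complex hyperbolic. Section \ref{ss:loc} describes the developing map near a mirror, Section \ref{ss:herm} provides the invariant Hermitian form, and Section \ref{ss:ball} shows that the image lies in the ball. As in \cite{CHL,Shen}, the last step is a continuity argument along a complete curve.

For $\kappa\in K_0$ we call
\[
e_H=\frac{1-\kappa_H}{m_H}
\]
the \emph{relative exponent} at $H$. Let $K_{\mathrm{hyp}}$ be the connected component of $0$ in the set of $\kappa\in K_0$ for which $\rho_\kappa$ is irreducible and $0<e_H<1$ for all $H$. Since $\rho_0$ is irreducible, $K_{\mathrm{hyp}}$ is an open neighbourhood of $0$ in $K_0$.

\subsection{The developing map near a mirror}\label{ss:loc}

\begin{lemma}\label{lem:loc}
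Suppose $0<e_H<1$. Near a point that lies on $H$ and on no other mirror, put $u=w^{m_H}$. There is a decomposition $V=V'\oplus\C\varepsilon$ such that the developing map is $[Z]$, where
\[
Z=b(u,y)+u^{e_H}a(u,y)\,\varepsilon .
\]
Here $a$ and $b$ are holomorphic, $a(0,y)\neq0$, the map $b$ takes values in $V'$, and $y\mapsto[b(0,y)]\in\PP(V')$ is a local biholomorphism. Locally in $\kappa$ these data can be chosen continuously.
\end{lemma}

\begin{proof}
Lift the reflections in $H$ to $V$ so that they fix $v^\perp$. The invariant sections of $\cO\otimes V$ form a free module over the ring of functions of $(u,y)$. A basis consists of $wv$ and a basis of $v^\perp$.

After a twist by a scalar form, which does not affect the developing map, we may assume that the residue of $A_i$ is $\kappa_H$ times the projection onto $\C v$. Since $A_i$ is invariant, its block from $\C v$ to $v^\perp$ becomes holomorphic in $(u,y)$ in the above basis, and the opposite block becomes logarithmic. So the connection has a logarithmic pole along $u=0$. Its residue has image $\C wv$, with eigenvalue $e_H$ on that line.

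As $e_H\notin\Z$, there is a holomorphic frame $f_0,\dots,f_n$, continuous in $\kappa$, with $\nabla f_0=e_H(du/u)f_0$ and $\nabla f_j=0$ for $j>0$; see \cite{De}. Let $V'$ be the span of $f_1,\dots,f_n$, put $\varepsilon=u^{-e_H}f_0$, and write the affine section of $\cL$ as $z=b+af_0$. This gives the formula.

Since $\nabla z\equiv dz$ modulo $z$, the sections $z$, $\nabla_{u\partial_u}z$, $\nabla_{\partial_{y_1}}z,\dots,\nabla_{\partial_{y_{n-1}}}z$ form a basis of the module. At $u=0$ their determinant is $\pm e_H\,a\det(b,\partial_yb)$, so this is nonzero.
\end{proof}

\subsection{The Hermitian form}\label{ss:herm}

Let $\Pi$ be the orbifold fundamental group of $\Gamma\backslash\B^\circ$. It is finitely generated and contains $\pi_1(U)$ as a normal subgroup. Let $\sigma_H\in\Pi$ be a loop around $u=0$. The kernel of $\Pi\to\Gamma$ is normally generated by the elements $\sigma_H^{m_H}$. The Dunkl structure has a holonomy $\bar\rho_\kappa:\Pi\to\mathrm{PGL}(V)$, which extends the projectivization of $\rho_\kappa$ and is continuous in $\kappa$. By Lemma \ref{lem:loc}, if $0<e_H<1$ then $\bar\rho_\kappa(\sigma_H)$ is a complex reflection with eigenvalue $\exp(2\pi ie_H)$.

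\begin{lemma}\label{lem:rigid}
Let $r,r':\Pi\to\mathrm{PGL}(V)$ be sufficiently close to $\bar\rho_0$. Suppose that for every $H$ the elements $r(\sigma_H)$ and $r'(\sigma_H)$ are complex reflections with the same eigenvalue. Then $r$ and $r'$ are conjugate by an element close to $1$.
\end{lemma}

\begin{proof}
Using generators of $\Pi$, we view homomorphisms as points of a power of $\mathrm{PGL}(V)$. Let $\Sigma$ be a local slice through $\bar\rho_0$ for the conjugation action. Every nearby homomorphism is conjugate to a point of $\Sigma$ by an element close to $1$. If the lemma fails, there are therefore pairs $r_j\neq r_j'$ in $\Sigma$ that satisfy the hypothesis and tend to $\bar\rho_0$.

A subsequence of their normalized differences converges to a nonzero tangent vector of $\Sigma$. This vector is a cocycle $\eta:\Pi\to\g$ and is not a coboundary. The reflections $r_j(\sigma_H)$ and $r_j'(\sigma_H)$ are conjugate by an element whose distance from $1$ is at most a constant times their distance from each other. Hence $\eta$ restricts to a coboundary on $\langle\sigma_H\rangle$, and so $\eta(\sigma_H^{m_H})=0$. Thus $\eta$ descends to $\Gamma$, which contradicts $H^1(\Gamma,\g)=0$.
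\end{proof}

\begin{proposition}\label{prop:herm}
Along any path in $K_{\mathrm{hyp}}$ starting at $0$ there is a continuous family of Hermitian forms $h_\kappa$ of signature $(n,1)$ such that $h_0=\langle\,,\rangle$ and $\bar\rho_\kappa(\Pi)\subset\PU(h_\kappa)$.
\end{proposition}

\begin{proof}
Let $*$ denote the adjoint for $\langle\,,\rangle$. The $e_H$ are real, so for small $\kappa$ Lemma \ref{lem:rigid} applies to $\bar\rho_\kappa$ and $(\bar\rho_\kappa^{\,*})^{-1}$. Hence $\rho_\kappa$ and $(\rho_\kappa^*)^{-1}$ are conjugate up to a character with values in the $(n+1)$st roots of unity. This character is close to $1$ on generators, so it is trivial. We conclude that
\[
\operatorname{tr}\rho_\kappa(\gamma^{-1})=\overline{\operatorname{tr}\rho_\kappa(\gamma)}\qquad(\gamma\in\pi_1(U))
\]
for small $\kappa$, and then for all $\kappa\in K_0$ by analyticity.

If $\rho_\kappa$ is irreducible, it therefore preserves a nondegenerate Hermitian form, unique up to a real factor. By uniqueness the form can be chosen continuously along the path, and its signature is constant. Since $\pi_1(U)$ is normal in $\Pi$, the group $\bar\rho_\kappa(\Pi)$ preserves the form up to real factors. These factors are positive because $n\neq1$.
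\end{proof}

\subsection{The image of the developing map}\label{ss:ball}

Fix a general one dimensional linear section $C=X^*\cap\Lambda$, where $\Lambda$ is a linear subspace of codimension $n-1$. It is a complete curve in $X'$. We write $[Z]$ for the developing map and $h_\kappa(Z)$ for $h_\kappa(Z,Z)$. The sign of $h_\kappa(Z)$ is a well defined function on $U$.

\begin{lemma}\label{lem:levi}
If $C$ has a neighbourhood $N$ such that $h_\kappa(Z)<0$ on $N\cap U$, then $h_\kappa(Z)<0$ on $U$.
\end{lemma}

\begin{proof}
Suppose that the closed set $W=\{h_\kappa(Z)\geq0\}\subset U$ contains a point $x$. Let $\Lambda'$ be the span of $\Lambda$ and $x$. Then $\Sigma=X^*\cap(\Lambda'-\Lambda)$ is a closed subvariety of the affine space $\Lambda'-\Lambda$, and all its components have dimension at least $2$. The set $W\cap\Sigma$ is bounded, because it avoids $N$.

Choose a polynomial $P$ that vanishes on $\Sigma-U$ but not at $x$. The strictly plurisubharmonic function $\|\cdot\|^2+\log|P|$ attains a maximum on $W\cap\Sigma$, at a point $p$ say. Since $h_\kappa(Z(p))\geq0$, there is a hyperplane through $Z(p)$ on which $h_\kappa\geq0$. Its preimage meets $\Sigma$ in an analytic germ at $p$ of positive dimension. This germ lies in $W$, contrary to the maximum principle.
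\end{proof}

\begin{theorem}\label{thm:hyp}
For $\kappa\in K_{\mathrm{hyp}}$ the developing map takes its values in the ball of $h_\kappa$. Consequently $\B^\circ$ carries a $\Gamma$-invariant K\"ahler metric which is locally complex hyperbolic and has cone angle $2\pi(1-\kappa_H)$ at the general point of $H$. On $\Gamma\backslash\B$ the cone angle is $2\pi e_H$.
\end{theorem}

\begin{proof}
Take a path in $K_{\mathrm{hyp}}$ starting at $0$, and consider the set of its parameters for which $h_\kappa(Z)<0$ on $U$. This set contains the initial point. It is closed: in a limit we have $h_\kappa(Z)\leq0$, and the inequality is strict because the developing map is open.

To see that it is open, let $\kappa$ belong to it. In Lemma \ref{lem:loc}, the spaces $V'$ and $\C\varepsilon$ are the eigenspaces of a unitary reflection, so they are orthogonal. Thus
\begin{equation}\label{eq:norm}
h_\kappa(Z)=h_\kappa(b)+|u|^{2e_H}|a|^2h_\kappa(\varepsilon),
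\end{equation}
and this is continuous in $(u,y,\kappa)$, also at $u=0$. Letting $u\to0$ gives $h_\kappa(b(0,y))\leq0$. The map $y\mapsto[b(0,y)]$ is open and $h_\kappa$ is nondegenerate on $V'$, so in fact $h_\kappa(b(0,y))<0$.

By compactness of $C$, the hypothesis of Lemma \ref{lem:levi} now holds for all nearby parameters. This proves openness. The statement on cone angles follows from Lemma \ref{lem:loc} and \eqref{eq:norm}.
\end{proof}

\section{Structures from modular forms}\label{sec:mod}

It remains to find nonzero elements of $K_0$. In Section \ref{ss:lift} we obtain them from modular forms. In Section \ref{ss:eis} we apply this to Eisenstein series, and in Section \ref{ss:pic} we compute $K_0$ for the Eisenstein--Picard modular groups in all dimensions $n\geq3$.

\subsection{The lift}\label{ss:lift}

Let $\mathfrak o$ be the ring of integers of an imaginary quadratic field. Let $L\subset V$ be an $\mathfrak o$-lattice of rank $n+1$ on which $Q(v)=\langle v,v\rangle$ takes integer values. With the form $(x,y)=2\,\mathrm{Re}\langle x,y\rangle$ it is an even $\Z$-lattice of signature $(2n,2)$, and we write $L^\vee$ for its dual. The Weil representation $\rho_L$ of $\mathrm{SL}_2(\Z)$ on $\C[L^\vee/L]$ is given on the generators $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\tau$ by
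\[
\mathfrak e_\mu\mapsto e^{2\pi iQ(\mu)}\mathfrak e_\mu
\qquad\text{and}\qquad
\mathfrak e_\mu\mapsto\frac{i^{1-n}}{\sqrt{|L^\vee/L|}}\sum_\nu e^{-2\pi i(\mu,\nu)}\mathfrak e_\nu .
\]
Let $\Gamma$ be the image in $\PU(V)$ of a subgroup $\widetilde\Gamma$ of finite index in $\mathrm U(L)$. We choose $\Gamma_1$ inside a neat principal congruence subgroup that acts trivially on $L^\vee/L$. For $m>0$ put
\[
Z(m,\mu)=m\sum_{\substack{v\in\mu+L,\ Q(v)=m\\ \text{mod }\Gamma_1}}[H_v]\otimes\pi_v\in H^2(X,\g),
\]
where $H_v=\B\cap\PP(v^\perp)$. As usual $q=e^{2\pi i\tau}$.

\begin{proposition}[Funke--Millson]\label{prop:fm}
The series $\Theta(\tau)=\sum_{m>0,\,\mu}Z(m,\mu)q^m\mathfrak e_\mu$ is a cusp form of weight $n+3$ and type $\rho_L$, with coefficients in $H^2(X,\g)$.
\end{proposition}

\begin{proof}
We apply \cite[Theorem 1.1]{FM} in signature $(2n,2)$ and genus one, with the harmonic part of $\mathrm{Sym}^2_{\mathbb R}V$ as coefficients. Give the special divisor $\mathcal D_v$ of the orthogonal symmetric space the harmonic projection of $v\cdot v$ as its coefficient. The theorem states that the generating series of these cycles is a holomorphic cusp form of weight $(n+1)+2$, and that it is the cohomology class of the theta series of a Schwartz form of that weight. The theta series of the cosets of $L$ in $L^\vee$ transform under $\rho_L$.

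The ball embeds in the orthogonal symmetric space and meets $\mathcal D_v$ transversally in $H_v$. The equivariant linear map $\mathrm{Sym}^2_{\mathbb R}V\to\g$ given by $v\cdot v\mapsto Q(v)\pi_v$ kills the invariant tensor, so it factors through the harmonic projection. Pulling back to $X$ and applying this map gives $\Theta$.
\end{proof}

Let $f=\sum a(m,\mu)q^m\mathfrak e_\mu^*$ be a weakly holomorphic modular form of weight $-(n+1)$ for the dual of $\rho_L$. For a hyperplane $H\subset\B$ put
\[
\kappa_f(H)=\sum_{0\neq v\in L^\vee,\ v\perp H}Q(v)\,a(-Q(v),v).
\]
This is a finite sum.

\begin{definition}
The form $f$ is \emph{reflective} for $\Gamma$ if its principal part is real and $\widetilde\Gamma$-invariant, and $\kappa_f(H)=0$ whenever $H$ is not a mirror of $\Gamma$.
\end{definition}

\begin{theorem}\label{thm:lift}
Let $f$ be a reflective form of weight $-(n+1)$. For every real $t$ there is a unique Dunkl structure on $\B^\circ$ with multiplicity $t\kappa_f$. If $t\kappa_f\in K_{\mathrm{hyp}}$, and in particular if $|t|$ is small, it defines a $\Gamma$-invariant complex hyperbolic metric with cone angle $2\pi(1-t\kappa_f(H))$ along each mirror $H$.
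\end{theorem}

\begin{proof}
The pairing of $f$ with $\Theta$ is a weakly holomorphic form of weight $2$ for $\mathrm{SL}_2(\Z)$, with coefficients in $H^2(X,\g)$. By the residue theorem its constant term vanishes. This constant term is
\[
\sum_{m>0,\,\mu}a(-m,\mu)Z(m,\mu)=c(\kappa_f).
\]
So $\kappa_f\in K_0$, and Theorems \ref{thm:proj} and \ref{thm:hyp} apply.
\end{proof}

\subsection{Eisenstein series}\label{ss:eis}

Put $\omega=e^{2\pi i/3}$. For $k\geq3$ with $k\equiv n+1$ modulo $2$, let $E_k$ be the Eisenstein series of weight $k$ for the dual of $\rho_L$ with constant term $\mathfrak e_0^*$ \cite[\S1.2]{Br}. It is invariant under $\mathrm U(L)$ and has real Fourier coefficients. Let $\Delta$ be the normalized cusp form of weight $12$.

\begin{theorem}\label{thm:eis}
Let $3\leq n\leq8$, and suppose that one of the following holds:
\begin{enumerate}
\item $\mathfrak o=\Z[\omega]$ and $\sqrt{-3}\,L^\vee\subset L$;
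\item $\mathfrak o=\Z[i]$ and $2Q(L^\vee)\subset\Z$.
\end{enumerate}
Then $f=E_{11-n}/\Delta$ is reflective for $\Gamma=\PU(L)$. If $L$ contains a vector $r$ with $Q(r)=1$ that is primitive in the $\mathfrak o$-module $L^\vee$, then $\kappa_f\neq0$. In that case the metric of $\Gamma\backslash\B$ lies in a nontrivial family of complex hyperbolic cone metrics.
\end{theorem}

\begin{proof}
The form $f$ has weight $-(n+1)$. Its principal part consists of $q^{-1}\mathfrak e_0^*$ and of terms $q^{-m}\mathfrak e_\mu^*$ with $0<m<1$. So a vector $v$ contributes to $\kappa_f$ only if either $v\in L$ and $Q(v)=1$, or $0<Q(v)<1$.

Put $\delta=\sqrt{-3}$ in case (1) and $\delta=2$ in case (2). For $v\in L^\vee$ we have $\langle L,v\rangle\subset\delta^{-1}\mathfrak o$. Hence the reflection in $v$ with eigenvalue $\zeta$ preserves $L$ as soon as
\[
\frac{1-\zeta}{\delta\,Q(v)}\,v\in L .
\]
In case (1) this holds with $\zeta=\omega$ if $v\in L$ and $Q(v)=1$. Otherwise $Q(v)\in\{\frac13,\frac23\}$, and it holds with $\zeta=-1$. In case (2) we have $2L^\vee\subset L$, and $Q(v)$ is $1$ or $\frac12$, so it holds with $\zeta=-1$. Thus $f$ is reflective.

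Finally, only the unit multiples of $r$ contribute to $\kappa_f(H_r)$, so $\kappa_f(H_r)=|\mathfrak o^\times|\neq0$.
\end{proof}

\begin{example}
Let $L$ be the orthogonal sum of the standard lattice $\Z[\omega]^{n-1}$ and a plane with isotropic basis $x,y$ such that $\langle x,y\rangle=1/\sqrt{-3}$. This plane is even and unimodular over $\Z$, and it represents $1$. So all hypotheses of Theorem \ref{thm:eis} hold, for each $n$ from $3$ to $8$.
\end{example}

\subsection{The Eisenstein--Picard modular groups}\label{ss:pic}

Let $L_n=\Z[\omega]^{n+1}$ with
\[
Q(x)=-|x_0|^2+|x_1|^2+\dots+|x_n|^2,
\]
and let $\Gamma=\PU(L_n)$. For $n=4$ the quotient is the moduli space of stable cubic surfaces \cite{ACT}. Every self-dual Hermitian $\Z[\omega]$-lattice of signature $(n,1)$ is isometric to $L_n$ \cite{Al}.

The reflection in a primitive vector $v$ with eigenvalue $\zeta$ preserves $L_n$ if and only if $Q(v)$ divides $1-\zeta$. So there are two kinds of mirrors. The \emph{short} ones have $Q(v)=1$ and $m_H=6$, and the \emph{long} ones have $Q(v)=2$ and $m_H=2$. Each kind forms one orbit, by Witt's theorem at every prime and strong approximation for $\mathrm{SU}(v^\perp)$ \cite{Shi}. We write $\kappa=(\kappa_1,\kappa_2)$ accordingly, so that $c(\kappa)=\kappa_1c_1+\kappa_2c_2$.

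\begin{lemma}\label{lem:nonzero}
The class $c_1$ is nonzero.
\end{lemma}

\begin{proof}
Let $D_1\subset X$ be the image of a short mirror $H$. Another short mirror $H'$ can meet $H$ only orthogonally, because the inner product of the two unit vectors is then an element of $\Z[\omega]$ of absolute value less than $1$. We have $\operatorname{tr}\pi_H^2=\frac{n}{n+1}$ and $\operatorname{tr}\pi_H\pi_{H'}=-\frac1{n+1}$.

Restrict $c_1$ to $D_1$ and pair it with $\pi_H$. The result is $\frac{n}{n+1}$ times the class of the normal bundle, minus $\frac1{n+1}$ times the class of an effective divisor. The normal bundle is $\cL^{-1}$, and $\cL$ has positive curvature. So this class has negative degree on a general complete curve in $D_1$.
\end{proof}

\begin{lemma}\label{lem:rel}
For $3\leq n\leq8$ we have $c_2=3(n-4)c_1$.
\end{lemma}

\begin{proof}
Put $k=n+3$, and let $g=6c_1q+12c_2q^2+\cdots$ be the component of $\Theta$ at $\mathfrak e_0$. Since $L_n^\vee=L_n/\sqrt{-3}$, the sum of all components of $\Theta$ is $\frac13g(\tau/3)$. Proposition \ref{prop:fm} therefore gives
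\[
g(\tau+1)=g(\tau),\qquad g\Bigl(-\frac1{3\tau}\Bigr)=\Bigl(\frac{\sqrt3\,\tau}{i}\Bigr)^kg(\tau).
\]
By Hecke \cite{He}, the holomorphic forms with this transformation law are the weighted homogeneous polynomials in
\[
\vartheta=\sum_{x\in\Z[\omega]}q^{|x|^2}=1+6q+\cdots,\qquad
\Delta_3=\eta(\tau)^6\eta(3\tau)^6=q-6q^2+\cdots,
\]
which have weights $1$ and $6$. As $6\leq k\leq11$ and $g$ has no constant term, $g$ is a multiple of $\Delta_3\vartheta^{n-3}=q+6(n-4)q^2+\cdots$.
\end{proof}

\begin{theorem}\label{thm:sharp}
Let $\Gamma=\PU(L_n)$ with $n\geq3$.
\begin{enumerate}
\item If $n\leq8$, the Dunkl structures form exactly one line. Their relative exponents are
\[
e_{\mathrm{long}}=\tfrac12-t,\qquad e_{\mathrm{short}}=\tfrac16+(n-4)t\qquad(t\in\mathbb R),
\]
and they are complex hyperbolic for small $|t|$.
\item If $n\geq9$, the only Dunkl structure is the standard one.
\end{enumerate}
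\end{theorem}

\begin{proof}
For $n\leq8$, Lemmas \ref{lem:nonzero} and \ref{lem:rel} show that $K_0$ consists of the pairs $(\kappa_1,\kappa_2)=(-6(n-4)t,\,2t)$. So (1) follows from Theorems \ref{thm:proj} and \ref{thm:hyp}.

For (2), let $N$ be any positive definite self-dual $\Z[\omega]$-lattice of rank $n-3$, and let $\nu(N)$ be its number of vectors of norm $1$. We have $L_n\cong L_3\oplus N$. Let $V_3$ be the span of $L_3$ and $\B_3$ its ball. We restrict cohomology classes to the quotient of $\B_3$, and then apply the equivariant projection $\g\to\mathfrak{sl}(V_3)$. Denote by $c_1',c_2'$ the two classes attached to $L_3$.

Consider a mirror $H_v$, with $v=v'+v''$, $v'\in L_3$ and $v''\in N$. If $v'=0$, then $\pi_v$ projects to zero. If $v'\neq0$ and $Q(v')\leq0$, then $H_v$ misses $\B_3$. Otherwise $H_v$ meets $\B_3$ transversally in $H_{v'}$, and $\pi_v$ projects to $\frac{Q(v')}{Q(v)}\pi_{v'}$. In this last case either $v''=0$, or the mirror is long and $Q(v')=Q(v'')=1$. Each short mirror of $\B_3$ lies on exactly $\nu(N)$ long mirrors of the second sort. Using Lemma \ref{lem:rel} for $L_3$, we find
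\[
c_1\mapsto c_1',\qquad c_2\mapsto c_2'+\tfrac12\nu(N)\,c_1'=\bigl(\tfrac12\nu(N)-3\bigr)c_1' .
\]
Since $c_1'\neq0$, every $\kappa\in K_0$ satisfies
\[
\kappa_1+\bigl(\tfrac12\nu(N)-3\bigr)\kappa_2=0 .
\]

The Coxeter--Todd lattice is a self-dual $\Z[\omega]$-lattice of rank $6$ with no vectors of norm $1$ \cite{CS}. If $n\geq9$ we may take for $N$ its sum with $\Z[\omega]^{n-9}$, and we may also take $N=\Z[\omega]^{n-3}$. The values $\nu(N)=6(n-9)$ and $\nu(N)=6(n-3)$ give two independent equations. Hence $K_0=0$, and Theorem \ref{thm:proj} finishes the proof.
\end{proof}

Because $\kappa$ was not assumed small, the theorem also restricts the orbifold structures with other reflection orders.

\begin{corollary}
Let $\Gamma=\PU(L_n)$. Suppose that $\Gamma\backslash\B^\circ$ has a complex hyperbolic structure which extends as an orbifold structure over the general points of the long and the short mirror, with orders $p$ and $p'\geq2$, where also $p\geq2$. Then
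\[
\frac1{p'}=\frac16+(n-4)\Bigl(\frac12-\frac1p\Bigr).
\]
If $n\geq7$, then $(p,p')=(2,6)$ and the structure is the standard one.
\end{corollary}

\begin{proof}
Let $p_H$ be the new order at $H$, and put $\kappa_H=1-m_H/p_H$. Near a general point of $H$, in suitable affine coordinates on the target, the developing map is $(u^{1/p_H}a(u,y),b(u,y))$ with $a$ a unit. It is thus the composite of a local biholomorphism that commutes with the reflections in $H$ and the map $(w,y)\mapsto(w^{1-\kappa_H},y)$. By the chain rule for Schwarzians and Hartogs' theorem, we have a Dunkl structure with relative exponents $1/p_H$. Now apply Theorem \ref{thm:sharp}. For $n=7$ and $n=8$ the displayed equation has only the solution $(2,6)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} D. Allcock, \emph{New complex- and quaternion-hyperbolic reflection groups}, Duke Math. J. 103 (2000).

\bibitem{ACT} D. Allcock, J. Carlson, D. Toledo, \emph{The complex hyperbolic geometry of the moduli space of cubic surfaces}, J. Algebraic Geom. 11 (2002).

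\bibitem{BHH} G. Barthel, F. Hirzebruch, T. H\"ofer, \emph{Geradenkonfigurationen und Algebraische Fl\"achen}, Vieweg, 1987.

\bibitem{Bo1} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).

\bibitem{Bo2} R. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem{Br} J. H. Bruinier, \emph{Borcherds products on $O(2,l)$ and Chern classes of Heegner divisors}, Lecture Notes in Math. 1780, Springer, 2002.

\bibitem{CS} J. H. Conway, N. J. A. Sloane, \emph{The Coxeter--Todd lattice, the Mitchell group, and related sphere packings}, Math. Proc. Cambridge Philos. Soc. 93 (1983).

\bibitem{CHL} W. Couwenberg, G. Heckman, E. Looijenga, \emph{Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES 101 (2005).

\bibitem{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

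\bibitem{DM} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem{Deraux} M. Deraux, \emph{Non-arithmetic ball quotients from a configuration of elliptic curves in an Abelian surface}, Comment. Math. Helv. 93 (2018).

\bibitem{FM} J. Funke, J. Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. 128 (2006); arXiv:math/0408050.

\bibitem{GR} H. Garland, M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\mathbb R$-)rank $1$ semisimple Lie groups}, Ann. of Math. 92 (1970).

\bibitem{GoM} W. Goldman, J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

\bibitem{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

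\bibitem{He} E. Hecke, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung}, Math. Ann. 112 (1936).

\bibitem{HK} C. Hodgson, S. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998).

\bibitem{JM} D. Johnson, J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in: Discrete groups in geometry and analysis, Birkh\"auser, 1987.

\bibitem{Kl} B. Klingler, \emph{Un th\'eor\`eme de rigidit\'e non-m\'etrique pour les vari\'et\'es localement sym\'etriques hermitiennes}, Comment. Math. Helv. 76 (2001).

\bibitem{Mok} N. Mok, \emph{Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume}, in: Perspectives in analysis, geometry, and topology, Birkh\"auser, 2012.

\bibitem{Pa} D. Panov, \emph{Polyhedral K\"ahler manifolds}, Geom. Topol. 13 (2009).

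\bibitem{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem{Shen} D. Shen, \emph{Geometric structures on the complement of a toric mirror arrangement}, arXiv:1808.10252.

\bibitem{Shi} G. Shimura, \emph{Arithmetic of unitary groups}, Ann. of Math. 79 (1964).

\bibitem{We} A. Weil, \emph{On discrete subgroups of Lie groups II}, Ann. of Math. 75 (1962).

\bibitem{Yo} M. Yoshida, \emph{Fuchsian differential equations}, Vieweg, 1987.

\bibitem{Yu} C. Yu, \emph{A nonarithmetic lattice from a mirror in the Couwenberg--Heckman--Looijenga construction}, arXiv:2611.00270.

\end{thebibliography}

\end{document}
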